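# A short proof of diffusive mixing for lozenge tilings of the hexagon

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aggarwal and Toninelli proved that the single-flip Glauber dynamics on lozenge tilings of the regular hexagon of side $N$ has mixing time between $\kappa N^2$ and $C_\delta N^{2+\delta}$, for every $\delta>0$. We give a short elementary proof. Beyond basic facts on Markov chains, it uses only MacMahon's formula and the FKG and Ahlswede–Daykin inequalities. It also gives the stronger bounds $\kappa N^2\log N\le t_{\rm mix}\le CN^2\log^3N$. The upper bound holds uniformly over all hexagons with sides at most $N$.

## 1. Introduction

Let $Q=\{1,\dots,a\}\times\{1,\dots,b\}\times\{1,\dots,c\}$, ordered coordinatewise. We call its elements *cubes*. Let $\Omega$ be the set of down-sets of $Q$, ordered by inclusion. Viewed from the direction $(1,1,1)$, the elements of $\Omega$ are the lozenge tilings of the hexagon with sides $a,b,c$. An elementary rotation of three lozenges adds or removes one cube.

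The *Glauber dynamics* performs each legal addition or removal of a cube at rate $1$. It is reversible for the uniform measure $\mu_1$. Let $P_t=e^{t\mathcal L}$ be its semigroup and $t_{\rm rel}$ its inverse spectral gap, and put
$$\Delta(t)=\max_{I\in\Omega}\|P_t(I,\cdot)-\mu_1\|_{\rm TV},\qquad t_{\rm mix}=\inf\{t:\Delta(t)\le 1/4\}.$$

### Previous results

Take $a=b=c=N$. Luby, Randall and Sinclair [LRS] proved polynomial mixing for a non-local dynamics that adds or removes whole towers of cubes. Wilson [W] showed that its mixing time has order $N^2\log N$. Comparison arguments then gave the bounds $N^{6+o(1)}$ [RT] and $N^{4+o(1)}$ [CMST] for the Glauber dynamics. The conjectured order is $N^2\log N$; see [CMT2].

For other domains, Caputo, Martinelli and Toninelli [CMT2] proved the bound $N^2\log^{12}N$ when the boundary condition is approximately planar. Laslier and Toninelli [LT1, LT2] obtained $N^{2+o(1)}$ for smooth limit shapes without frozen regions. Neither result covers the hexagon.

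The best previous result for the hexagon is that of Aggarwal and Toninelli [AT, Theorem 1.1]: for every $\delta>0$,
$$\kappa N^2\le t_{\rm mix}\le C_\delta N^{2+\delta}.\tag{1}$$
To my knowledge, theirs is the only previous proof. It builds on [CMT2, LT1, LT2] and on concentration estimates for the height function. It requires a multiscale induction, with separate arguments in the bulk, at the arctic curve and at the tangency points, and detailed expansions of volume-tilted limit shapes.

### What is new

**Theorem 1.** *There is an absolute constant $C$ such that, for all $a,b,c\ge1$ with $n=\max(a,b,c)\ge2$,*
$$\frac{n^2}{12}\le t_{\rm rel}\le Cn^2\log^2n,\qquad \frac{\log 2}{12}\,n^2\le t_{\rm mix}\le Cn^2\log^3n .$$

This contains (1), the case $N=1$ being trivial. The main contribution is the proof, given in Sections 2–6. It uses no limit shapes, determinantal formulas, height concentration estimates, censoring or induction on scales. It uses no earlier mixing bound.

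The same method gives a lower bound of the conjectured order. It is proved in Section 7 and is not needed for (1).

**Theorem 2.** *If $a=b=c=N$, then $t_{\rm mix}\ge\kappa N^2\log N$ for an absolute constant $\kappa>0$.*

We do not prove the matching upper bound $O(N^2\log N)$.

### The idea, and its sources

We compare the law of the dynamics with the measures $\mu_q(I)\propto q^{|I|}$ as $q$ increases to $1$. One differentiation reduces the comparison to a static inequality. For an increasing function $g$, the covariance of $g$ with the volume must be at most about $n^2$ times the total influence of $g$.

Summation by parts along any one coordinate axis writes this covariance as a weighted sum of influences. At $q=1$, each weight is at most of order $n^2$ times a squared tower length, so long towers are the only obstacle. But there are three axes, and so three expressions for the same covariance. A cube in the interior of a tower in one direction has trivial towers in the other two. Comparing the three expressions therefore shows that long towers occur only where they carry a small coefficient.

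Several ingredients have precedents.

- Moving barriers are the method of [CMT2], and barriers with a decreasing volume tilt are due to [AT]. We use the tilted measures themselves in place of their limit shapes. Varying an external field also appears in the field dynamics; see [FY] for monotone systems.
- Lemma 4 is a $q$-deformation of Wilson's observation [W] that diagonal sums obey a heat equation under tower moves. Exponential weights were used for biased surfaces in [GPR, CMT1].
- Lemma 6 is a variant of the Daykin–Daykin–Paterson inequality [DDP]. See [CP] for proofs of such inequalities by the Ahlswede–Daykin method.

## 2. Notation and standard tools

Write $V(I)=|I|$ and $\mathbf 1_x(I)=\mathbf 1\{x\in I\}$. For $0<q\le1$ let
$$\mu_q(I)=\frac{q^{|I|}}{Z(q)},\qquad [k]=\frac{1-q^k}{1-q}\quad(\text{with }[k]=k\text{ if }q=1).$$
Expectation and covariance under $\mu_q$ are denoted by $\mathbb E_q$ and $\operatorname{Cov}_q$.

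A cube $x\notin I$ is *addable* if $I\cup\{x\}\in\Omega$. A cube $x\in I$ is *removable* if $I\setminus\{x\}\in\Omega$. Put
$$\nabla_xg(I)=\begin{cases}g(I\cup\{x\})-g(I)&\text{if $x$ is addable},\\0&\text{otherwise},\end{cases}\qquad \operatorname{Inf}_q(g)=\sum_{x\in Q}\mathbb E_q\nabla_xg .$$
The letter $C$ denotes absolute constants, which we do not optimize.

We use three classical theorems.

**MacMahon's formula** [S, §7.21]:
$$Z(q)=\prod_{i=1}^a\prod_{j=1}^b\frac{[c+i+j-1]}{[i+j-1]}.\tag{2}$$

**The FKG inequality** [FKG]. If $f,g:\Omega\to\mathbb R$ are increasing, then $\operatorname{Cov}_q(f,g)\ge0$. It applies because $\Omega$ is a distributive lattice and $\mu_q(I\cup I')\mu_q(I\cap I')=\mu_q(I)\mu_q(I')$.

**The Ahlswede–Daykin inequality** [AD], in the following special case. For finite $X\subset\mathbb Z^m$ put $\omega(X)=\sum_{h\in X}q^{h_1+\dots+h_m}$. Then
$$\omega(X)\,\omega(Y)\le\omega(X\vee Y)\,\omega(X\wedge Y).\tag{3}$$
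Here $X\vee Y$ and $X\wedge Y$ consist of the coordinatewise maxima and minima of the pairs in $X\times Y$.

We also use two basic facts about the dynamics. First, give each cube two rate-one Poisson clocks, one to attempt its addition and one to attempt its removal. This couples all initial states and preserves inclusion. So $P_t$ preserves increasing functions. Moreover, all trajectories have met once those started from $\emptyset$ and $Q$ have met, so
$$\Delta(t)\le P_tV(Q)-P_tV(\emptyset).\tag{4}$$
Second, let $f$ be an eigenfunction for the spectral gap. Evaluating $P_tf$ at a point where $|f|$ is maximal gives
$$e^{-t/t_{\rm rel}}\le2\Delta(t).\tag{5}$$

## 3. Reduction to a covariance inequality

Fix $\alpha=10^{-4}$. Sections 4–6 prove the following.

**Proposition 3.** *There is an absolute constant $C_0$ such that the following holds for all large $n$, with $R=C_0n^2\log^2n$. For every $q\in[n^{-\alpha},1)$ and every increasing $g:\Omega\to[0,1]$,*
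$$\operatorname{Cov}_q(g,V)\le R\operatorname{Inf}_q(g)+1/n .$$

**Proof of Theorem 1.**

*Upper bounds.* There are finitely many boxes for each $n$, so we may assume that $n$ is large. For any $g$,
$$\frac{d}{dq}\mathbb E_qg=\frac1q\operatorname{Cov}_q(g,V),\qquad \mathbb E_q\mathcal Lg=(1-q)\operatorname{Inf}_q(g).$$
The second identity follows by pairing each addition with the reverse removal, since $\mu_q(I\cup\{x\})=q\mu_q(I)$.

Given $0<q_0<q_1<1$, let $q=q(t)$ solve $q'=q(1-q)/R$ with $q(0)=q_0$. It reaches $q_1$ at time
$$T=R\log\frac{q_1(1-q_0)}{q_0(1-q_1)}.$$
With $g_t=P_{T-t}g$, the two identities give
$$\frac d{dt}\mathbb E_{q(t)}g_t=\frac{1-q}{R}\Big(\operatorname{Cov}_q(g_t,V)-R\operatorname{Inf}_q(g_t)\Big).\tag{6}$$

Take $q_0=n^{-\alpha}$ and $q_1=1-n^{-4}$, so that $T\le5R\log n$. Let $g:\Omega\to[0,1]$ be increasing. Proposition 3 applies to every $g_t$, so integrating (6) gives
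$$\mathbb E_{q_1}g\le\mathbb E_{q_0}P_Tg+\frac{5\log n}{n}.$$
We have $\mu_{q_1}\ge q_1^{n^3}\mu_1\ge(1-1/n)\mu_1$. By (2), we also have
$$\mu_{q_0}(\emptyset)\ge\prod_{i,j\ge1}\big(1-q_0^{i+j-1}\big)\ge1-\sum_{k\ge1}kq_0^k\ge1-2q_0.$$
Hence
$$\mathbb E_1g\le P_Tg(\emptyset)+3n^{-\alpha}.$$

Taking the complement of $I$ and reflecting through the centre of $Q$ reverses the order on $\Omega$ and preserves the dynamics. So also $P_Tg(Q)\le\mathbb E_1g+3n^{-\alpha}$. After rescaling, every increasing $g:\Omega\to\mathbb R$ therefore satisfies
$$P_Tg(Q)-P_Tg(\emptyset)\le n^{-\alpha/2}\big(g(Q)-g(\emptyset)\big).$$
Iterating from $g=V$ and using (4) gives $\Delta(kT)\le n^{3-k\alpha/2}$ for all integers $k\ge1$. The choice $k=8/\alpha$ gives $t_{\rm mix}\le Cn^2\log^3n$. Letting $k\to\infty$ and using (5) gives $t_{\rm rel}\le 2T/(\alpha\log n)\le Cn^2\log^2n$.

*Lower bounds.* By symmetry assume $c=n$. The uniform law on $m$ consecutive integers has variance $(m^2-1)/12$. So differentiating the logarithm of (2) twice in $\log q$ gives
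$$\operatorname{Var}_{\mu_1}V=\sum_{i=1}^a\sum_{j=1}^b\frac{(c+i+j-1)^2-(i+j-1)^2}{12}=\frac{abc(a+b+c)}{12}.\tag{7}$$
The Dirichlet form of $V$ is the expected number of addable cubes, which is at most $ab$. Thus $t_{\rm rel}\ge n^2/12$. Finally, $t_{\rm mix}\ge t_{\rm rel}\log2$ by (5). ∎

## 4. An exact identity in each direction

From now on $q<1$ is fixed, and we drop it from $\mu_q$, $\mathbb E_q$, $\operatorname{Cov}_q$ and $\operatorname{Inf}_q$.

Let $e_1,e_2,e_3$ be the unit vectors. If $x$ is addable to $I$ and $d\in\{1,2,3\}$, define the *tower lengths* $A_d,B_d\ge1$ at $x$ as follows:

- $A_d$ is the number of cubes $x,\ x+e_d,\ x+2e_d,\dots$ that can be added to $I$ in succession;
- $B_d-1$ is the number of cubes $x-e_d,\ x-2e_d,\dots$ that can be removed from $I$ in succession.

Define the random variable
$$r_d(x)=q^{1-B_d}[A_d][B_d]\quad\text{if $x$ is addable},\qquad r_d(x)=0\quad\text{otherwise}.$$

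For direction $3$ we use the stack heights $h_{ij}=\#\{k:(i,j,k)\in I\}$. These identify $\Omega$ with the *plane partitions* in the box: the $a\times b$ arrays with entries in $\{0,\dots,c\}$ that are weakly decreasing in both indices. Set $h_{0j}=h_{i0}=c$ and $h_{a+1,j}=h_{i,b+1}=0$, and let
$$L_{ij}=\max(h_{i+1,j},h_{i,j+1}),\qquad U_{ij}=\min(h_{i-1,j},h_{i,j-1}).$$
Given the other stacks, $h_{ij}$ has law proportional to $q^h$ on $\{L_{ij},\dots,U_{ij}\}$. The cube $(i,j,k)$ is addable exactly when $h_{ij}=k-1<U_{ij}$, and then
$$A_3=U_{ij}-k+1,\qquad B_3=k-L_{ij}.$$

Finally, put $w_3(x)=q^{x_3-\min(x_1,x_2)}$, define $w_1$ and $w_2$ by permuting coordinates, and let
$$W_d=\sum_{x\in Q}w_d(x)\mathbf 1_x .$$
Each $W_d$ tends to $V$ as $q\to1$.

**Lemma 4.** *For each $d$ there is a deterministic function $\theta_d$ on $Q$ such that, for every $g:\Omega\to\mathbb R$,*
$$\operatorname{Cov}(g,W_d)=\sum_{x\in Q}\theta_d(x)\,\mathbb E\big[r_d(x)\nabla_xg\big].\tag{8}$$
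*It satisfies $0\le\theta_d(x)\le2n[n]\,w_d(x)$ and $\theta_d(x+e_d)=q\,\theta_d(x)$.*

**Proof.** By symmetry take $d=3$.

*Step 1: one stack.* Put $D_{ij}=(1+q)[h_{ij}]-[L_{ij}]-q[U_{ij}]$. Fix the other stacks and drop the indices. The function
$$F(k)=([k]-[L])([U]-[k-1])=q^{L+k-1}[k-L][U-k+1]$$
vanishes at $k=L$ and at $k=U+1$. It also satisfies
$$F(h)-F(h+1)=q^{h-1}([h]-[L])-q^h([U]-[h])=q^{h-1}D.$$
Summation by parts gives
$$\sum_{h=L}^Uq^hg(h)D=q\sum_{k=L+1}^UF(k)\big(g(k)-g(k-1)\big).$$
The state $h=k-1$ has weight $q^{k-1}$, and in that state $qF(k)=q^{k-1}\cdot q^kr_3(i,j,k)$. Averaging over the other stacks gives
$$\mathbb E[gD_{ij}]=\sum_{k=1}^cq^k\,\mathbb E\big[r_3(i,j,k)\nabla_{(i,j,k)}g\big].\tag{9}$$
In particular $\mathbb ED_{ij}=0$.

*Step 2: one diagonal.* For $-b<t<a$ let $S_t=\sum_{i-j=t}q^{-i}[h_{ij}]$, summed over the stacks of the box. Let $S_{-b}=S_a=0$.

The maximum and minimum of two numbers add up to their sum. So consecutive stacks on diagonal $t$ satisfy
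$$[L_{ij}]+[U_{i+1,j+1}]=[h_{i+1,j}]+[h_{i,j+1}].$$
At the last stack of the diagonal, $[L_{ij}]=[h_{i+1,j}]+[h_{i,j+1}]$, because one of these heights is $0$. At the first stack, $[U_{ij}]=[h_{i,j-1}]+[h_{i-1,j}]-[c]$, because one of these heights is $c$.

Each stack on the diagonals $t\pm1$ occurs exactly once on these right-hand sides. Therefore
$$\sum_{i-j=t}q^{-i}D_{ij}=(1+q)S_t-qS_{t+1}-S_{t-1}+\text{const}.\tag{10}$$

*Step 3: inversion.* Write $t_+=\max(t,0)$. For $-b\le t\le a$ and $-b<s<a$, let
$$G(t,s)=q^{(t-s)_+}\frac{[b+\min(t,s)]\,[a-\max(t,s)]}{[a+b]},\qquad u_t=\sum_{-b<s<a}G(t,s)\,q^{1+s_+}.\tag{11}$$
Then $u_{-b}=u_a=0$. We claim that for $-b<t<a$,
$$(1+q)G(t,s)-qG(t-1,s)-G(t+1,s)=\mathbf 1\{t=s\}.$$
For $t\ne s$ this holds because $G(\cdot,s)$ is a linear combination of $1$ and $q^t$ on each of the ranges $t\le s$ and $t\ge s$. For $t=s$, put $\xi=[b+s]$ and $\eta=[a-s]$, and use $q[m-1]=[m]-1$. The left side, multiplied by $[a+b]$, is
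$$(1+q)\xi\eta-(\xi-1)\eta-\xi(\eta-1)=\xi+q^{b+s}\eta=[a+b].$$
This proves the claim.

Now multiply (10) by $u_t$ and sum over $t$. Since $(i-j)_+-i=-\min(i,j)$, we get
$$\sum_{i,j}u_{i-j}\,q^{-i}D_{ij}=\sum_tq^{1+t_+}S_t+\text{const}=W_3+\text{const}.$$
The left side has mean zero, so it equals $W_3-\mathbb EW_3$. Thus (9) gives (8) with
$$\theta_3(i,j,k)=q^{k-i}u_{i-j}.\tag{12}$$

The two bracketed integers in the numerator of $G$ are nonnegative and have sum at most $a+b\le2n$. So $0\le G(t,s)\le[n]q^{(t-s)_+}$. Since $(t-s)_++s_+\ge t_+$, this gives $0\le u_t\le2n[n]q^{t_+}$, which is the stated bound on $\theta_3$. ∎

## 5. Two simple estimates

In Sections 5 and 6, $n$ is large and $q=e^{-\lambda}$ with $0<\lambda\le\alpha\log n$.

The first estimate lets us ignore the cubes at which the weights $w_d$ are very large. Let $m(x)$ be the median of $x_1,x_2,x_3$, and set
$$M=\frac4\lambda+20\sqrt{\frac{\log n}{\lambda}},\qquad \Lambda=q^{-M}=e^{4+20\sqrt{\lambda\log n}}\le e^4n^{1/5}.$$
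If $\lambda\le1/\log n$, then $\Lambda\le e^{24}$. Otherwise $[n]\le1+1/\lambda\le1+\log n$. In both cases
$$\Lambda^3[n]\le Cn.\tag{13}$$

Call $x$ *near* if $m(x)\le M$, and *far* otherwise. The minimum of any two coordinates is at most $m(x)$. Hence
$$w_d(x)\le q^{-m(x)},\qquad w_1(x)+w_2(x)\ge q^{x_1}+q^{x_2}\ge q^{m(x)}.\tag{14}$$

**Lemma 5.** *If $x$ is far, then both $\mu(x\in I)$ and $\mu(x\text{ is addable})$ are at most $n^{-50}q^{m(x)}$.*

**Proof.** Let $m=m(x)$, and assume by symmetry that $x_1,x_2\ge m$. If $x\in I$, then the bottom layer of $I$ is a Young diagram $\nu$ with at least $m^2$ cells. The other layers, lowered by one, form an element of $\Omega$. These two objects determine $I$, so
$$\mu(x\in I)\le\sum_{|\nu|\ge m^2}q^{|\nu|}\le q^{m^2/2}\prod_{k\ge1}\frac1{1-q^{k/2}} .$$
The logarithm of the product is at most
$$\int_0^\infty-\log(1-e^{-\lambda v/2})\,dv=\frac{\pi^2}{3\lambda}\le\frac{\lambda m^2}4,$$
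where we used $m\ge4/\lambda$. So $\mu(x\in I)\le q^{m^2/4}$. Adding $x$ shows that $\mu(x\text{ is addable})\le q^{-1}\mu(x\in I)$.

Finally, $m\ge20\sqrt{\log n/\lambda}\ge2000$. So $q^{m^2/4-m-1}\le q^{m^2/8}\le n^{-50}$, which gives both bounds. ∎

The second estimate concerns tower lengths. For a cube $y$, let $\mathbf P_y$ and $\mathbf E_y$ denote probability and expectation under $\mu$ conditioned on $y$ being addable.

**Lemma 6.** *Let $H$ be any one of the six tower lengths $A_d,B_d$ at $y$. For all integers $s,t\ge0$,*
$$\mathbf P_y(H>s+t)\le\mathbf P_y(H>s)\,\mathbf P_y(H>t).$$

**Proof.** By symmetry take $d=3$, and write $y=(i,j,k)$. Consider integer arrays indexed by the stacks other than $(i,j)$. For $v=(v_1,v_2)\in\mathbb Z^2$, let $X(v)$ be the set of such arrays that extend to a plane partition in the box both with $h_{ij}=v_1$ and with $h_{ij}=v_2$. Put $\phi(v)=\omega(X(v))$. Then
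$$\mathbf P_y(A_3>s)=\frac{\phi(k-1,k+s)}{\phi(k-1,k)},\qquad \mathbf P_y(B_3>s)=\frac{\phi(k-1-s,k)}{\phi(k-1,k)}.$$

If $h$ and $h'$ are plane partitions in the box, then so are $(h-t)\vee h'$ and $h\wedge(h'+t)$. Here $t$ is subtracted from or added to every entry. Therefore
$$(X(v)-t)\vee X(v')\subset X\big((v-t)\vee v'\big),$$
$$(X(v)-t)\wedge X(v')\subset X\big(v\wedge(v'+t)\big)-t .$$
Apply (3) to $X(v)-t$ and $X(v')$. The shift by $t$ multiplies both sides by the same power of $q$, so
$$\phi(v)\,\phi(v')\le\phi\big((v-t)\vee v'\big)\,\phi\big(v\wedge(v'+t)\big).$$
For $A_3$, take $v=(k-1,k+s+t)$ and $v'=(k-1,k)$. For $B_3$, take $v=(k-1,k)$ and $v'=(k-1-s-t,k)$. ∎

## 6. Comparing the three directions

The geometric input is the following. At any addable cube $y$,
$$\text{if }d\ne d',\text{ then }A_d=1\text{ or }B_{d'}=1.\tag{15}$$
Indeed, suppose that both exceed $1$. Then $z=y+e_d-e_{d'}$ lies in $Q$. Since $y+e_d$ can be added right after $y$, and $z<y+e_d$, we have $z\in I$. Since $y-e_{d'}$ is removable from $I$, and $z>y-e_{d'}$, we have $z\notin I$. This is a contradiction.

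**Lemma 7.** *Let $\min(i,j)\le M$ and $0\le L<U\le c$. If $\mu(L_{ij}=L,\ U_{ij}=U)\ge n^{-12}$, then*
$$\theta_3(i,j,L+1)\,[U-L]^2\le Cn^2\log^2n .$$

**Proof.** Put $\ell=\lfloor[U-L]/2\rfloor$ and $J=\lceil140\log n\rceil$. By Lemma 4 and (13),
$$\theta_3(i,j,L+1)\le2n[n]\Lambda\le Cn^2.$$
This settles the case $\ell\le J$.

Assume now that $\ell>J$, and put
$$s=\lfloor(\ell-1)/J\rfloor\ge1,\qquad y=(i,j,L+\ell).$$
We have $2\ell\le U-L$ and $2\ell\le1/(1-q)$. The second inequality gives $q^\ell\ge1/2$, and in particular $q\ge1/2$. It follows that $\theta_3(i,j,L+1)\le2\theta_3(y)$. Also $[U-L]\le2\ell+2\le6sJ$. So it suffices to prove
$$\theta_3(y)\,s^2\le Cn^2.\tag{16}$$

*Step 1: the tower at $y$ in direction 3 is usually long.* The event
$$\{L_{ij}=L,\ U_{ij}=U,\ h_{ij}=L+\ell-1\}$$
has probability at least $n^{-12}q^{\ell-1}/(n+1)\ge n^{-14}$. On this event $y$ is addable and $A_3,B_3\ge\ell>sJ$. In particular,
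$$p:=\mu(y\text{ is addable})\ge n^{-14},$$
so $y$ is near by Lemma 5.

By Lemma 6, $\mathbf P_y(A_3>s)^J\ge\mathbf P_y(A_3>sJ)\ge n^{-14}$, and likewise for $B_3$. Since $n^{-14/J}\ge e^{-1/10}\ge0.9$,
$$\mathbf P_y(A_3>s)\ge0.9,\qquad\mathbf P_y(B_3>s)\ge0.9 .\tag{17}$$
As $[s]\ge sq^s\ge s/2$, we obtain
$$\mathbf E_yr_3(y)\ge0.8\,[s]^2\ge s^2/5.\tag{18}$$

*Step 2: the other two towers at $y$ are short.* Let $d\in\{1,2\}$. By (15) and (17), both $\mathbf P_y(A_d>1)$ and $\mathbf P_y(B_d>1)$ are at most $0.1$. Lemma 6 then gives
$$\mathbf P_y\big(\max(A_d,B_d)\ge t\big)\le2\cdot10^{1-t}\qquad(t=1,2,\dots).$$
Since $q\ge1/2$, we have $r_d(y)\le A_d2^{B_d}\le4^{\max(A_d,B_d)}$. Hence
$$\mathbf E_yr_d(y)\le\sum_{t\ge1}2\cdot10^{1-t}\,4^t<14 .\tag{19}$$

*Step 3: comparison.* With $g=\mathbf 1_y$, only the term $x=y$ survives in (8). Thus
$$\operatorname{Cov}(\mathbf 1_y,W_d)=p\,\theta_d(y)\,\mathbf E_yr_d(y)\qquad(d=1,2,3).\tag{20}$$
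By FKG, $0\le\operatorname{Cov}(\mathbf 1_y,\mathbf 1_x)\le\mu(x\in I)$ for every cube $x$. If $x$ is near, then (14) gives $w_3(x)\le\Lambda^2(w_1(x)+w_2(x))$. If $x$ is far, then (14) and Lemma 5 give $w_3(x)\mu(x\in I)\le n^{-50}$. Summing over $x$,
$$\operatorname{Cov}(\mathbf 1_y,W_3)\le\Lambda^2\operatorname{Cov}(\mathbf 1_y,W_1+W_2)+n^{-47}.$$
Substitute (20), divide by $p$, and use (18) and (19). Since $y$ is near, $\theta_d(y)\le2n[n]\Lambda$. We get
$$\theta_3(y)\,\frac{s^2}5\le56\,n[n]\Lambda^3+n^{-33}.$$
By (13), this proves (16). ∎

**Proof of Proposition 3.** Let $K=Cn^2\log^2n$ be the bound in Lemma 7, and put $\rho_d(x)=\theta_d(x)r_d(x)$. We claim that for all $d$ and $x$,
$$\mathbb E\big[\rho_d(x)\,\mathbf 1\{\rho_d(x)>K\}\big]\le n^{-5}.\tag{21}$$

By symmetry take $d=3$, and write $x=(i,j,k)$. When $x$ is addable, Lemma 4 gives
$$\rho_3(x)=\theta_3(i,j,L_{ij}+1)[A_3][B_3]\le\theta_3(i,j,L_{ij}+1)[U_{ij}-L_{ij}]^2\le2n^4q^{-m(x)}.$$
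If $x$ is far, (21) now follows from Lemma 5.

If $x$ is near, then $\rho_3(x)\le2n^4\Lambda\le n^5$ and $\min(i,j)\le M$. By Lemma 7, the event $\rho_3(x)>K$ forces $(L_{ij},U_{ij})$ to take a value that has probability less than $n^{-12}$. There are at most $n^2$ values with $L_{ij}<U_{ij}$. So $\mu(\rho_3(x)>K)\le n^{-10}$, and (21) follows.

If $x_d$ is the smallest coordinate of $x$, then $w_d(x)\ge1$. Hence $W_1+W_2+W_3-V$ is increasing. For an increasing $g:\Omega\to[0,1]$ we have $0\le\nabla_xg\le1$. So FKG, (8) and (21) give
$$\operatorname{Cov}(g,V)\le\sum_{d=1}^3\operatorname{Cov}(g,W_d)=\sum_{d=1}^3\sum_{x\in Q}\mathbb E\big[\rho_d(x)\nabla_xg\big]\le3K\operatorname{Inf}(g)+3n^{-2}.$$
This is the proposition, with $R=3K$. ∎

The proof of Theorem 1, and hence of (1), is complete.

## 7. Complement: proof of Theorem 2

We run the comparison (6) in the opposite direction. Let $a=b=c=n$. By Theorem 1 we may assume that $n$ is large.

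Let $1-1/n\le q<1$, so that $q^n\ge1/4$. Then $w_d\le4$, so $12V-W_1-W_2-W_3$ is increasing. By (11), $G(t,s)\ge n/C$ whenever $|t|,|s|\le n/2$. By (12), it follows that $\theta_3(x)\ge n^2/C$ whenever $|x_1-x_2|\le n/2$.

Every cube has two coordinates that differ by at most $n/2$. Hence $\theta_1+\theta_2+\theta_3\ge n^2/C$ throughout $Q$. Also $r_d\ge1$ at addable cubes. So FKG and (8) give, for every increasing $g$,
$$\operatorname{Cov}_q(g,V)\ge R'\operatorname{Inf}_q(g),\qquad R'=n^2/C .$$

Use (6) with $R'$ in place of $R$, with $q_0=1-1/n$, and with $q_1=\exp(-n^{-3/2})$. Then $T\ge\frac12R'\log n$, and
$$\mathbb E_{q_0}P_Tg\le\mathbb E_{q_1}g$$
for every increasing $g$. Choose $g$ to be the indicator of the increasing event $\{I:\mu_{q_1}(I)\le\mu_1(I)\}$. This gives
$$\Delta(T)\ge\mathbb E_1g-\mathbb E_{q_1}g=1-\sum_I\min\big(\mu_1(I),\mu_{q_1}(I)\big)\ge1-\frac{Z(\sqrt{q_1})}{\sqrt{Z(1)Z(q_1)}},$$
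where we bounded each minimum by the geometric mean.

For $q=e^{-z}$ and integers $m\ge1$ with $0\le mz\le1$,
$$\log[m]=\log m-\frac{(m-1)z}2+\frac{(m^2-1)z^2}{24}+O(m^4z^4).$$
So (2) and (7) give, for $0\le z\le n^{-3/2}$,
$$\log Z(e^{-z})=\log Z(1)-\frac{n^3z}2+\frac{n^4z^2}8+O(1).$$
Therefore $\Delta(T)\ge1-e^{-n/32+O(1)}>1/4$, and $t_{\rm mix}\ge T\ge\frac12R'\log n$. ∎

## References

[AD] R. Ahlswede and D. E. Daykin, An inequality for the weights of two families of sets, their unions and intersections, *Z. Wahrsch. Verw. Gebiete* 43 (1978), 183–185.

[AT] A. Aggarwal and F. Toninelli, Mixing times for Glauber dynamics of lozenge tilings of the hexagon, arXiv:2605.26664 (2026).

[CMST] P. Caputo, F. Martinelli, F. Simenhaus and F. L. Toninelli, "Zero" temperature stochastic 3D Ising model and dimer covering fluctuations: a first step towards interface mean curvature motion, *Comm. Pure Appl. Math.* 64 (2011), 778–831.

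[CMT1] P. Caputo, F. Martinelli and F. L. Toninelli, Convergence to equilibrium of biased plane partitions, *Random Structures Algorithms* 39 (2011), 83–114; arXiv:0903.5079.

[CMT2] P. Caputo, F. Martinelli and F. L. Toninelli, Mixing times of monotone surfaces and SOS interfaces: a mean curvature approach, *Comm. Math. Phys.* 311 (2012), 157–189; arXiv:1101.4190.

[CP] S. H. Chan and I. Pak, Multivariate correlation inequalities for $P$-partitions, arXiv:2212.11954.

[DDP] D. E. Daykin, J. W. Daykin and M. S. Paterson, On log concavity for order-preserving maps of partial orders, *Discrete Math.* 50 (1984), 221–226.

[FKG] C. M. Fortuin, P. W. Kasteleyn and J. Ginibre, Correlation inequalities on some partially ordered sets, *Comm. Math. Phys.* 22 (1971), 89–103.

[FY] W. Feng and M. Yang, Rapid mixing of Glauber dynamics for monotone systems via entropic independence, arXiv:2507.11031.

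[GPR] S. Greenberg, A. Pascoe and D. Randall, Sampling biased lattice configurations using exponential metrics, *Proc. SODA* (2009), 76–85.

[LRS] M. Luby, D. Randall and A. Sinclair, Markov chain algorithms for planar lattice structures, *SIAM J. Comput.* 31 (2001), 167–192.

[LT1] B. Laslier and F. L. Toninelli, Lozenge tilings, Glauber dynamics and macroscopic shape, *Comm. Math. Phys.* 338 (2015), 1287–1326.

[LT2] B. Laslier and F. Toninelli, The mixing time of the lozenge tiling Glauber dynamics, *Ann. H. Lebesgue* 6 (2023), 907–940.

[RT] D. Randall and P. Tetali, Analyzing Glauber dynamics by comparison of Markov chains, *J. Math. Phys.* 41 (2000), 1598–1615.

[S] R. P. Stanley, *Enumerative Combinatorics*, Vol. 2, Cambridge University Press, 1999.

[W] D. B. Wilson, Mixing times of lozenge tiling and card shuffling Markov chains, *Ann. Appl. Probab.* 14 (2004), 274–325.
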